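# An Oka principle on compact curves and the Lawson homology of rationally connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a rationally connected complex projective manifold and $C$ a compact Riemann surface. We prove a parametric Oka principle for holomorphic maps $C\to Y$. Families that may bubble away from a graph $K\subset C$ form a space weakly equivalent to the space of continuous maps $K\to Y$. We deduce that the cycle map $L_1H_k(Y)\to H_k(Y,\mathbb Z)$ on Lawson homology is an isomorphism for every $k\ge2$.

## 1. Introduction

The Oka principle says that, over a Stein base, holomorphic maps into a flexible target have the same homotopy theory as continuous maps. Prezelj's paper [Pr] belongs to the effort to extend it to bases containing compact subvarieties. There the base is 1-convex, and the section is already holomorphic near the exceptional set and stays fixed on it. This leaves open what survives of the Oka principle on the compact part itself.

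We answer this for compact curves and rationally connected targets. The degree must be allowed to change, so we allow bubbling.

**Definition 1.1.** Let $Y\subset\mathbb P^N$ and let $\Lambda$ be a compact metric space. A *family* over $\Lambda$ is a collection of holomorphic maps $s(\cdot,\lambda):C\to Y$ that has a *lift* near every point of $C\times\Lambda$. A lift is a continuous map $p(z,\lambda)\in\mathbb C^{N+1}$, holomorphic and not identically zero in $z$ for each $\lambda$, with $s=[p]$ wherever $p\neq0$. The family is *regular* at a point if $s$ is continuous near that point.

A *graph* $K\subset C$ is a finite, possibly empty, union of points and piecewise smooth arcs meeting only at endpoints. Let $\mathcal S_K(C,Y)$ be the simplicial set of families over the simplices $\Delta^j$ that are regular along $K\times\Delta^j$.

**Theorem A.** *Let $Y$ be a rationally connected projective manifold, $C$ a compact connected Riemann surface, and $K\subset C$ a graph.*

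1. *Restriction $\mathcal S_K(C,Y)\to\operatorname{Map}(K,Y)$ is a weak homotopy equivalence. In particular, the space $\mathcal S_\emptyset(C,Y)$ of rational maps is contractible.*
2. *Let $(\Lambda,\Lambda_0)$ be a finite polyhedral pair and $u:K\times\Lambda\to Y$ a continuous map. Suppose that over $\Lambda_0$ it is the restriction of a family $s$ regular along $K$. Then $s$ extends to families over $\Lambda$, regular along $K$, which converge to $u$ uniformly on $K\times\Lambda$.*

Rational connectedness is necessary. If (1) holds for $K=\{0,\infty\}\subset\mathbb P^1$, some self-map of $Y\times Y$ of degree one lifts to a family. That map is surjective, so any two points lie on a rational curve.

Let $Z_1(Y)$ be the topological group of algebraic one-cycles. The Lawson homology of one-cycles is $L_1H_k(Y)=\pi_{k-2}Z_1(Y)$.

**Theorem B.** *For every rationally connected complex projective manifold $Y$ and every $k\ge2$, the cycle map*
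$$L_1H_k(Y)\longrightarrow H_k(Y,\mathbb Z)$$
*is an isomorphism.*

Thus algebraic one-cycles on $Y$ have the weak homotopy type of topological two-cycles. By the Suslin–Voevodsky comparison of higher Chow groups and Lawson homology with finite coefficients (see [SV], [FW]), it follows that $CH_1(Y,j;\mathbb Z/m)\cong H_{j+2}(Y,\mathbb Z/m)$ for all $j\ge0$ and $m\ge1$.

### Previous results

Rationally connected manifolds are Oka [ADGWX], which settles the case of Stein sources. Approximation of a *single* map or section by algebraic ones is studied in [Go], [BW], [DGX] and [X1]. Gaitsgory [Ga] proved homological contractibility of the space of rational maps for targets covered by open subsets of affine space. Theorem A allows arbitrary parameters and all rationally connected targets.

The case $k=2$ of Theorem B is the integral Hodge conjecture for one-cycles together with the vanishing of their Griffiths group. Both were proved very recently; see [HW], [X2], [X3], and the account in [X4] of the work of Hu–Wu and Tian–Xu. Hu and Wu [HW] also show that the image of the cycle map contains the Hurewicz image. Further results in low degrees, including surjectivity in degree five under extra topological hypotheses, appear in [X5]. The statement with rational coefficients and the range $k>\dim Y$ are older [Pe], [Voi]. Compare also Tian's work on Kato homology [Ti].

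To my knowledge, Theorem A and the integral isomorphism in all degrees in Theorem B are new. The proofs do not use the recent results just listed. We make no claim about spaces of maps of one fixed degree, which are the subject of the Cohen–Jones–Segal conjecture.

### Ideas used

A family bubbles where its lift meets the vertex of the cone over $Y$. This vertex is the contracted exceptional set of a 1-convex manifold, and as in [Pr] we use sprays that degenerate there. Gluing of sprays is due to Gromov and Forstnerič [Fo]. Substituting a Runge approximant into a spray follows Kusakabe [Ku]. Lemma 5.1 is the recognition principle of Friedlander and Walker [FW]. Proposition 5.3 is inspired by Voevodsky [Voe].

## 2. Gluing and sprays

We assume $n=\dim Y\geq1$ and fix a Riemannian distance on $Y$. We use two standard facts (see [Ko, IV.3] and [DGX, §3]): $Y$ is simply connected, and through every point there is a curve $f:\mathbb P^1\to Y$ with $f^*TY$ ample.

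Auxiliary complex parameters $t,q$ range over polydiscs $T,Q$ centred at $0$. A map of $(z,t,q,\lambda)$ is *admissible* if it is continuous, and holomorphic in the complex variables.

We extend Definition 1.1 to open sets $\Omega\subset C$ and to complex parameters. Lifts must be admissible, and for each $\lambda$ the zeros of a lift must lie over finitely many values of $z$. Substituting an admissible function for a complex parameter then gives another family, each map being extended holomorphically across those values of $z$. Regularity is an open condition, and near a regular point there is a lift without zeros.

Let $C=A\cup B$ be an open cover and $R=A\cap B$. Choose $z_0\notin\overline R$ and $k\ge0$ with $H^1(C,\mathcal O(kz_0))=0$. On $\mathbb P^1$ we take $k=0$. Every bounded holomorphic function $c$ on $R$ splits as
$$c=\mathbf b c-\mathbf a c,\tag{2.1}$$
where $\mathbf a,\mathbf b$ are bounded linear operators into the bounded holomorphic sections of $\mathcal O(kz_0)$ over $A$ and $B$.

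To see this, take a smooth $\chi$ supported in $A$ with $1-\chi$ supported in $B$. Solve $\bar\partial v=c\,\bar\partial\chi$ by a fixed operator bounded in the sup norm. Put $\mathbf bc=\chi c-v$ and $\mathbf ac=(\chi-1)c-v$. These operators preserve admissibility.

**Lemma 2.1 (gluing).** *Let $\varepsilon_\nu(z,t,q,\lambda)$ be admissible maps from $R\times T\times Q\times\Lambda$ to the space of the variable $q$, tending uniformly to $0$. For large $\nu$ and $q\in\frac12Q$ there are admissible vectors $a_\nu,b_\nu$ of sections of $\mathcal O(kz_0)$ over $A,B$, tending uniformly to $0$, with*
$$b_\nu=a_\nu+\varepsilon_\nu(z,t,q+a_\nu,\lambda)\quad\text{on }R.$$
*They vanish at every $(t,q,\lambda)$ for which $\varepsilon_\nu(\cdot,t,q,\lambda)\equiv0$.*

*Proof.* By the Cauchy estimates, $c\mapsto\varepsilon_\nu(z,t,q+\mathbf ac,\lambda)$ is a contraction of the ball of radius $\sup|\varepsilon_\nu|$ for large $\nu$. Iterate from $c=0$ and apply $\mathbf a,\mathbf b$ to the fixed point. ∎

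**Lemma 2.2 (lifts).**

1. *Let $s$ be a family near $\overline\Omega$, where $\Omega$ is connected and $\overline\Omega\neq C$. Near any given parameter value, $s$ has a bounded lift on all of $\Omega$ which, at that value, vanishes only at irregular points. For a family on $\mathbb P^1$ the same holds with a lift by homogeneous polynomials.*
2. *Families without complex parameters glue over finite closed covers of $\Lambda$.*

*Proof.* (1) Write $\lambda$ for all the parameters and $\lambda_0$ for the given value. Choose a homogeneous coordinate $x_0$ not identically zero on $s(\cdot,\lambda_0)$. Only finitely many points $z_i\in\overline\Omega$ are irregular or are zeros of $x_0$. Choose lifts $p^i$ on small discs around them, without zeros if $z_i$ is regular.

On annuli around the $z_i$, the functions $r_i=p^i_0(z,\lambda)/p^i_0(z,\lambda_0)$ are close to $1$. Write $\log r_i=b-a$ by (2.1), with $z_0$ outside $\overline\Omega$ and the closed discs. Let $g_0$ be holomorphic on $C\setminus\{z_0\}$ with divisor $\sum_i\operatorname{div}p_0^i(\cdot,\lambda_0)$. Put $g=g_0e^ar_i$ on the discs and $g=g_0e^b$ outside.

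Then $g\cdot(1,x_1/x_0,\dots,x_N/x_0)$ is the required lift, since on each disc it is a unit times $p^i$. On $\mathbb P^1$, take $g_0$ to be a homogeneous polynomial and $k=0$.

(2) Near a point over $\Lambda_1\cap\Lambda_2$, let $p^1,p^2$ be lifts over the two closed sets, with $p^i_0\not\equiv0$. Extend $p_0^i$ continuously in $\lambda$, as a map to a disc algebra, to $\tilde p^i_0$. The lifts $\tilde p_0^2p^1$ and $\tilde p_0^1p^2$ agree over $\Lambda_1\cap\Lambda_2$. ∎

By (2), each $\mathcal S_K$ is a Kan complex, and homotopies of families can be concatenated.

A family is *dominating* along a set if it is regular there and its $q$-derivative at $q=0$ is surjective onto $TY$.

**Lemma 2.3 (sprays).** *Let $s(z,\lambda)$ be a family near $\overline\Omega\neq C$, with $\Omega$ connected, and suppose it is regular along a compact set $K\subset\Omega$. There is a family $\sigma(z,q,\lambda)$ on $\Omega$ with $\sigma|_{q=0}=s$, regular wherever $s$ is, and dominating along $K$.*

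*Proof.* Let $\widehat Y\subset\mathbb C^{N+1}$ be the affine cone. Choose finitely many polynomial vector fields tangent to $\widehat Y$ which vanish at $0$ and span its tangent bundle off $0$. Each has the form $x\mapsto J(x)x$ for a matrix $J(x)$. The composition of their flows therefore has the form $x\mapsto M(x,q)x$. Here $M$ is an invertible holomorphic matrix, defined for bounded $x$ and small $q$, with $M(x,0)=1$.

Cover $\Lambda$ by finitely many open sets carrying bounded lifts $p_i$ on $\Omega$ without zeros on $K$. Take a subordinate partition of unity $\chi_i$, and define
$$G_0=1,\qquad G_i=M\big(G_{i-1}p_i,\ \chi_i(\lambda)q_i\big)\,G_{i-1}.$$
All lifts are generically proportional, so by induction $G_i$ sends every lift into $\widehat Y$. If $G$ is the last of these matrices, $\sigma=Gs$ has the stated properties. ∎

**Lemma 2.4 (transition maps).** *Let $\sigma(z,t,q,\lambda)$ be defined and dominating near $\overline R\times\overline T\times\{0\}\times\Lambda$, where $\overline R\neq C$. For $q$ in some polydisc and $y$ uniformly close to $\sigma(z,t,q,\lambda)$, the equation $\sigma(z,t,q+e,\lambda)=y$ has an admissible solution $e$ with $|e|\le \mathrm{const}\cdot d(y,\sigma(z,t,q,\lambda))$.*

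*Proof.* For fixed $\lambda$, the kernel of $\partial_q\sigma|_{q=0}$ has a holomorphic complement near the Stein compact set $\overline R\times\overline T$, by Cartan's Theorem B. It remains a complement for nearby $\lambda$. Patch the resulting right inverses by a partition of unity on $\Lambda$. Then apply the inverse function theorem, with $e$ in the image of the patched right inverse. ∎

## 3. Approximation

**Proposition 3.1.** *There is $\delta>0$, depending only on $Y$, with the following property. Let $\Omega$ be connected with $\overline\Omega\ne C$, let $K,L\subset\Omega$ be disjoint compact sets, and let $\Lambda_0\subset\Lambda$ be closed. Let $s(z,\lambda)$ be a family near $\overline\Omega$, regular along $K\cup L$. Assume one of the following.*

*(a) $K$ is a graph, and $u:K\times\Lambda\to Y$ is continuous and homotopic to $s|_K$ relative to $\Lambda_0$.*

*(b) $u(z,t,\lambda)$ is an admissible map to $Y$ defined near $K\times\{0\}\times\Lambda$. On $K$, the maps $s$ and $u|_{t=0}$ agree over $\Lambda_0$, and both are within $\delta$ of a continuous map $c:\Lambda\to Y$.*

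*Then there are a polydisc $T$, which is a point in case (a), and families $s_\nu(z,t,\lambda)$ on $\Omega$, regular along $K\cup L$, with*
$$s_\nu\to u\text{ on }K,\qquad s_\nu\to s\text{ on }L,\qquad s_\nu(\cdot,0,\lambda)=s(\cdot,\lambda)\text{ for }\lambda\in\Lambda_0.\tag{3.1}$$
*The convergence is uniform in all variables.*

*Proof.* **Step 1: rational sprays.** Let $f:\mathbb P^1\to Y$ satisfy $f(0)=y$, with $f^*TY$ ample. Since $H^1(f^*TY(-2))=0$, the map $g\mapsto(g(0),g'(0))\in TY$ on the space of rational curves is a submersion at $f$. Hence there are a neighbourhood $U$ of $y$ and holomorphic maps
$$F_1,\dots,F_n:U\times\mathbb P^1\to Y,\qquad F_i(x,0)=x,$$
whose velocities at $0$ form a basis of $T_xY$ for each $x\in U$.

For small $w\in\mathbb C^n$ put $\Phi(x,w)=F_n(\cdots F_1(x,w_1)\cdots,w_n)$. Near the diagonal there is a holomorphic map $\ell$ with $\Phi(x,\ell(x,x'))=x'$ and $\ell(x,x)=0$.

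**Step 2: moves.** A *datum* is a continuous map on $K\times\Lambda$ in case (a), and an admissible germ along $K\times\{0\}\times\Lambda$ in case (b).

Call a $Y$-valued datum $v$ *reachable* if there are one polydisc $T$ and families $\sigma_\nu(z,t,q,\lambda)$ on $\Omega$, with $t\in T$ and $q\in Q_\nu$, such that:

- each $\sigma_\nu$ is regular along $K\cup L$ and dominating along $K$;
- the families $\sigma_\nu|_{q=0}$ satisfy (3.1) with $v$ in place of $u$.

By Lemma 2.3, $s$ is reachable.

A *move* replaces $v$ by $F(v,\xi)$. Here $F:U\times\mathbb P^1\to Y$ is one of the maps of Step 1, and $\xi$ is a scalar datum satisfying three conditions:

- $\xi$ is supported over a compact product $K_1\times\Lambda_1\subset K\times\Lambda$, with $K_1=K$ in case (b);
- $\xi$ vanishes on $K\times\{0\}\times\Lambda_0$;
- on $K_1\times\{0\}\times\Lambda_1$, the datum $v$ takes values in $U$ and $\partial_xF(v,\xi)$ is invertible.

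Off the support of $\xi$, the datum is unchanged.

*We claim that moves preserve reachability.* Shrink $T$ and choose a compact neighbourhood $\Lambda_2$ of $\Lambda_1$ so that the third condition holds on $K_1\times\overline T\times\Lambda_2$. Fix an approximant $\sigma=\sigma_\nu$ so close to $v$ that $\sigma|_{q=0}$ also satisfies it.

Choose an open set $A$ with $K_1\subset A\Subset\Omega\setminus L$ such that $\sigma$ is dominating and $U$-valued near $\overline A\times\overline T\times\{0\}\times\Lambda_2$. Let $B$ be the complement in $C$ of a compact neighbourhood of $K_1$ in $A$.

There are functions $\phi_j(z,t,\lambda)$ converging uniformly to $\xi$ on $K$ and to $0$ on $\overline B$, with the following properties. Each is a finite sum of terms $f(\lambda)t^\alpha r(z)$, with $r$ meromorphic on $C$ and without poles on $K\cup\overline B$. Each is supported over the interior of $\Lambda_2$ and vanishes when $t=0$ and $\lambda\in\Lambda_0$.

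To construct them, use Taylor expansion in $t$ and a fine partition of unity in $\lambda$, sampling at a point of $\Lambda_0$ whenever a support meets $\Lambda_0$. This reduces the problem to one function of $z$, extended by zero to $K\cup\overline B$.

In case (b), Runge's theorem applies. In case (a), the function vanishes near every point outside $K_1$. Near a point of $K_1$, the set $K\cup\overline B$ has area zero, so the function is locally a uniform limit of holomorphic functions by the Hartogs–Rosenthal theorem. Bishop's localization theorem and Runge's theorem then give global approximation. See [FFW] for these three theorems.

On $A\cap B$, Lemma 2.4 gives
$$F(\sigma,\phi_j)=\sigma(z,t,q+\varepsilon_j,\lambda),$$
where $\varepsilon_j\to0$, and $\varepsilon_j=0$ wherever $\phi_j=0$. Extend $\varepsilon_j$ by zero to all of $\Lambda$, and apply Lemma 2.1 with $z_0\notin\overline\Omega$. The two formulas
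$$F\big(\sigma(z,t,q+a_j,\lambda),\phi_j\big)\ \text{ on }A,\qquad \sigma(z,t,q+b_j,\lambda)\ \text{ on }\Omega\cap B$$
agree on the overlap.

They define a family. Indeed, $F$ locally has a lift by homogeneous polynomials without common zeros, so the first formula has lifts vanishing only over the poles of $\phi_j$.

The new family equals $\sigma$ when $t=0$ and $\lambda\in\Lambda_0$. It converges to $\sigma$ on $L$. On $K$ it converges, together with its $q$-derivative, to $F(\sigma,\xi)$, so it is dominating for large $j$. The polydisc $T$ was chosen independently of $\nu$. A diagonal sequence proves the claim.

**Step 3: joining data by moves.** Let $c:K\times\Lambda\to Y$ be continuous. Choose continuous cutoffs $\chi_1,\dots,\chi_m$ such that the sets $\{\chi_i=1\}$ cover $K\times\Lambda$. We require each $\chi_i$ to be supported in a compact product which $c$ maps into a compact subset of a set $U_i$ from Step 1.

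If two data $v,v'$ are close enough to $c$ at $t=0$, put
$$v_0=v,\qquad v_i=\Phi_i\big(v_{i-1},\ \chi_i\,\ell_i(v_{i-1},v')\big).$$
Then $v_i=v'$ wherever $\chi_i=1$ or $v_{i-1}=v'$. Hence $v_m=v'$. If $v=v'$ for $t=0$ and $\lambda\in\Lambda_0$, each step consists of $n$ moves. The required closeness depends only on the chosen sprays and compact subsets of the $U_i$.

In case (b), take the $\chi_i$ to be the pullbacks by $c:\Lambda\to Y$ of fixed cutoffs on $Y$. They do not depend on $z$, so the data remain admissible. This choice defines $\delta$.

In case (a), apply the construction with $c$ equal to each member of the homotopy, and use the compactness of $[0,1]$.

In both cases $u$ is obtained from $s$ by finitely many moves, so it is reachable. ∎

The next lemma passes from $\Omega$ to the compact curve. Let $w$ be a coordinate centred at $z_0$, defined near the closure of $D=\{|w|<1\}$. Put $R=\{\frac12<|w|<1\}$ and $\Omega_\rho=C\setminus\{|w|\le\rho\}$.

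**Lemma 3.2 (closing up).** *Let $s$ be a family near $\overline{\Omega}_{1/2}$, regular along $\overline R$ and along a compact set $L\subset C\setminus\overline D$. Let $s'$ be a regular family near $\overline D$. Suppose that on $\overline R$ they agree over $\Lambda_0$, and both are within $\delta$ of a continuous map $c:\Lambda\to Y$. Then there are families on $C$, regular along $L$, which converge to $s$ on $L$ and equal $s\cup s'$ over $\Lambda_0$.*

*Proof.* Let $\tau(z,t,\lambda)$ be a spray over $s'$ given by Lemma 2.3, dominating in $t$ along $\overline D$. Choose $k$ with $H^1(C,\mathcal O(kz_0))=0$. Apply Proposition 3.1(b) on $\overline R$ to
$$u(z,t,\lambda)=\tau(z,w^kt,\lambda).$$
By Lemma 2.4, the approximants satisfy $s_\nu=u(z,t+\varepsilon_\nu,\lambda)$ on $R$, with $\varepsilon_\nu\to0$.

Apply Lemma 2.1 to the cover $C=\Omega_{1/2}\cup D$, with $t$ in the role of $q$, and set $t=0$. The function $w^kb_\nu$ is holomorphic and small on $D$. So $s_\nu(z,a_\nu,\lambda)$ on $\Omega_{1/2}$ and $\tau(z,w^kb_\nu,\lambda)$ on $D$ glue to a family on $C$.

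Over $\Lambda_0$ we have $\varepsilon_\nu(\cdot,0,\lambda)=0$, and hence $a_\nu=b_\nu=0$. ∎

**Proposition 3.3 (lifting homotopies).** *Let $s$ be a family on $C$, regular along a nonempty graph $K$. Let $u:K\times\Lambda\to Y$ be homotopic to $s|_K$ relative to $\Lambda_0$. Then $u$ is a uniform limit of families on $C$ that are regular along $K$ and equal $s$ over $\Lambda_0$.*

*Proof.* The family $s$ is regular on a neighbourhood of $K$. In this neighbourhood choose a disc $\overline D$, disjoint from $K$, on which $s$ is within $\delta/2$ of $s(z_0,\cdot)$. Apply Proposition 3.1(a) on $\Omega_{1/4}$ with $L=\overline R$. Then apply Lemma 3.2 with $s'=s$ and $L=K$. ∎

## 4. Proof of Theorem A

Call a nonempty graph *cellular* if it is connected and its complementary components, the *faces*, are topological discs. Identify a coordinate neighbourhood in $Y$ of diameter less than $\delta$ with the unit ball $\mathbb B\subset\mathbb C^n$.

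**Proposition 4.1.** *Let $K$ be cellular. Let $s$ be a family on $C$ which is regular and $\mathbb B$-valued along $K$. Then $s$ is homotopic to the constant $0$ through such families.*

*Proof.* We close up the map on each face to a rational curve, and then shrink that curve into a bubble.

Choose uniformizing coordinates $w_j$ on the faces. Scale them so that $s$ is regular and $\mathbb B$-valued on
$$K'=C\setminus\textstyle\bigcup_j\{|w_j|<1\},$$
and so that the discs $\{|w_j|\le r\}$ are compact for some $r>1$. Put $A=\bigcup_j\{|w_j|<r\}$ and $B=\operatorname{int}K'$. Choose a further coordinate disc $\overline D$ disjoint from $K\cup\overline A$, with the notation of Lemma 3.2.

We first construct the homotopy on $\Omega_{1/4}$.

Apply Proposition 3.1(b) on $\Omega_{1/8}$ to the compact set $K''=K'\cap\overline\Omega_{1/4}$ and the datum
$$u=(1-\mu)s+\mu t,\qquad t\in\mathbb C^n,\quad(\lambda,\mu)\in\Lambda\times[0,1],$$
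relative to $\mu=0$. Setting $t=0$ gives a homotopy from $s$ to $\gamma(\cdot,0,\cdot)$. Here $\gamma(z,t,\lambda)$ is a family for which $\gamma-t$ is as small as we wish on $K''\times T\times\Lambda$, with $T$ fixed. All corrections below tend to zero with $\gamma-t$.

Apply Lemma 2.1 to $\gamma-t$ on the Riemann sphere with coordinate $w_j$. We obtain a family $\sigma_j$ on that sphere, given by
$$\gamma(w_j,t+a_j,\lambda)\ \text{ for }|w_j|<r,\qquad t+b_j\ \text{ for }|w_j|>1.$$

The maps $\sigma_j(w_j/\kappa,t,\lambda)$, for $0\le\kappa\le1$, again form a family. At $\kappa=0$ we take the constant map $\sigma_j(\infty,t,\lambda)$. Indeed, write $w_j=\zeta_1/\zeta_0$. By Lemma 2.2, $\sigma_j$ locally has a polynomial lift $p(\zeta_0,\zeta_1)$ that is nonzero at $\infty$. Then $p(\kappa\zeta_0,\zeta_1)$ lifts the rescaled family.

The rescaled family is close to $t$ for $|w_j|>1$, uniformly in $\kappa$. Apply Lemma 2.1 to the cover $C=A\cup B$, with the pole at the centre of $D$, and set $t=0$. We obtain a homotopy $\rho_\kappa$ on $\Omega_{1/4}$, given by
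$$\sigma_j(w_j/\kappa,a',\lambda)\ \text{ on }A,\qquad b'\ \text{ on }B\cap\Omega_{1/4}.$$

The family $\rho_0$ is regular and $\mathbb B$-valued everywhere, so it contracts linearly to $0$.

At the other end, $\rho_1=\gamma(z,h(z,\lambda),\lambda)$, where
$$h=a'+a_j(z,a',\lambda)\ \text{ on }A,\qquad h=\gamma(z,\cdot,\lambda)^{-1}(b')\ \text{ on }B\cap\Omega_{1/4}.$$
These formulas agree on the overlap, because there $\gamma(z,\cdot,\lambda)$ is injective on a fixed smaller polydisc. Thus $h$ is small and admissible. Scaling $h$ to zero joins $\rho_1$ to $\gamma(\cdot,0,\cdot)$.

Concatenation gives a homotopy from $s$ to $0$ on $\Omega_{1/4}$, which is regular and $\mathbb B$-valued along $K\cup\overline R$. Near $\overline D$, take the linear homotopy from $s$ to $0$. Lemma 3.2, applied with $L=K$ and relative to both ends, completes the proof. ∎

**Proof of Theorem A.** *Cellular $K$.* Suppose we are given a family $s$ over $S^{j-1}$, regular along $K$, and an extension $u:D^j\to\operatorname{Map}(K,Y)$ of $s|_K$. We must extend $s$ over $D^j$ so that its restriction to $K$ is homotopic to $u$ relative to $S^{j-1}$.

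Since $Y$ is simply connected, $\operatorname{Map}(K,Y)$ is path connected. This settles $j=0$. It also lets us assume that $u$ sends the centre of $D^j$ to the constant map $0\in\mathbb B$.

Regard $u$ as a homotopy from $s|_K$ to $0$. By Proposition 3.3, it is approximated by a homotopy of families starting at $s$. The last family of this homotopy is $\mathbb B$-valued along $K$, and Proposition 4.1 contracts it to $0$.

The concatenation, made stationary near its end, is a family over $D^j$. Since $\operatorname{Map}(K,\mathbb B)$ is convex, its restriction is homotopic to $u$ relative to $S^{j-1}$.

*Nonempty $K$.* Add finitely many arcs with endpoints in $K$ to obtain a cellular graph. Taking parallel copies of these arcs gives cellular graphs $K_1,K_2,\dots$ with $K_i\cap K_{i'}=K$ for $i\neq i'$. For each nonempty finite set $J$, the graph $K_J=\bigcup_{i\in J}K_i$ is also cellular.

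At each parameter value a family has only finitely many irregular points. So a family regular along $K$ is, locally in the parameter, regular along some $K_i$. By barycentric subdivision, as for singular simplices, the inclusion $\bigcup_i\mathcal S_{K_i}\subset\mathcal S_K$ is a weak equivalence.

A union of simplicial subsets is the homotopy colimit of their finite intersections. The cellular case therefore gives
$$\mathcal S_K\simeq\operatorname*{hocolim}_J\mathcal S_{K_J}\simeq\operatorname*{hocolim}_J\operatorname{Map}(K_J,Y),$$
compatibly with restriction to $K$.

Now $\operatorname{Map}(K_J,Y)$ is the fibre product of the surjective fibrations $\operatorname{Map}(K_i,Y)\to\operatorname{Map}(K,Y)$ for $i\in J$. Hence each homotopy fibre of the last homotopy colimit over $\operatorname{Map}(K,Y)$ is an infinite join of nonempty spaces. Such a join is weakly contractible, which proves (1) for nonempty $K$.

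*Empty $K$.* Repeat this argument with the $K_i$ distinct points, using the case just proved.

Finally, under the hypotheses of (2), part (1) extends $s$ to a family whose restriction is homotopic to $u$ relative to $\Lambda_0$. If $K$ is nonempty, Proposition 3.3 then gives the approximation. ∎

## 5. Proof of Theorem B

The cycle map will fit into a long exact sequence whose third term comes from zero-cycles on $Y$ over $\mathbb C(z)$. Effective zero-cycles are rational maps from $\mathbb P^1$ to symmetric powers of $Y$. These targets are singular, so Theorem A does not apply to them directly.

### 5.1. Descent

In this section, a *functor* is a functor on commutative $\mathbb C$-algebras that commutes with filtered colimits. Let $\mathcal C(\Lambda)$ be the algebra of continuous complex functions on $\Lambda$. For a functor $P$, define a simplicial object by
$$P_\bullet=P(\mathcal C(\Delta^\bullet)).$$
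For an affine or projective scheme $X$ of finite type, $X_\bullet$ is the singular complex of $X(\mathbb C)$.

A *test ring* is a valuation ring containing $\mathbb C$ whose fraction field is algebraically closed.

**Lemma 5.1** (cf. [FW]). *Suppose a map of bounded below chain complexes of abelian-group-valued functors is a quasi-isomorphism on all test rings. Then it is a quasi-isomorphism after applying $(\ )_\bullet$ and taking total complexes.*

*Proof.* The operation $(\ )_\bullet$ is exact. Passing to the homology functors of the cone, it suffices to show that $P_\bullet$ is acyclic whenever a functor $P$ vanishes on test rings.

Let $X$ be affine of finite type. Call $U=\{U_i\to X\}$ a *cover* if the $U_i$ form a finite affine open cover of a scheme proper and surjective over $X$. Put
$$P_U=\operatorname{coker}\big(\textstyle\bigoplus_i\mathbb Z[U_i]\to\mathbb Z[X]\big).$$
By the valuative criterion, $P_U$ vanishes on test rings. It is resolved by the augmented Čech complex of $U$. Hence $(P_U)_\bullet$ is acyclic, by cohomological descent for proper surjections and open covers [De, §5.3] with coefficients $\mathbb Q/\mathbb Z$.

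It remains to show that every $x\in P(X)$ vanishes on some cover. For then $P$ has a resolution by direct sums of functors $P_U$.

We may assume that $X=\operatorname{Spec}A$ is integral. Let $\Bbbk$ be an algebraic closure of its function field. Every valuation ring of $\Bbbk$ containing $A$ contains a finitely generated $A$-algebra on which $x$ vanishes. The space of these valuation rings is quasi-compact, so finitely many such algebras $A_i$ suffice.

Take projective compactifications of the $\operatorname{Spec}A_i$ over $X$. Let $X'$ be the closure of the image of $\operatorname{Spec}\Bbbk$ in their fibre product. Every point of $X'$ is the centre of a valuation ring of $\Bbbk$, so it maps into some $\operatorname{Spec}A_i$. This gives the required cover. ∎

### 5.2. Rational maps to symmetric powers

Call a polynomial, or a vector of polynomials, *primitive* if its coefficients generate the unit ideal. Let $A(z)$ be the localization of $A[z]$ at the primitive polynomials. For a variety $W$, define the functor
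$$S_W(A)=W(A(z)).$$

**Lemma 5.2.** *For a projective manifold $W$, we have $(S_W)_\bullet=\mathcal S_\emptyset(\mathbb P^1,W)$.*

*Proof.* A point of $\mathbb P^N(A(z))$ is a rank one direct summand of $A(z)^{N+1}$. It is generated by finitely many polynomial vectors $p_i$. For widely spaced integers $n_i$, the vector $\sum z^{n_i}p_i$ is primitive, and so it generates the summand.

Thus points of $W(A(z))$ are primitive vectors satisfying the equations of $W$, up to proportionality. For $A=\mathcal C(\Delta^j)$, such a vector is a lift of a family.

Conversely, a family has local polynomial lifts $p_i$ by Lemma 2.2. For a partition of unity $\chi_i$, the vector $\sum\chi_iz^{n_i}p_i$ is a global primitive lift. ∎

**Proposition 5.3.** *Let $\Sigma=\operatorname{Sym}^dY$, with $d\geq 1$. Then $(S_\Sigma)_\bullet$ has the integral homology of a point.*

*Proof.* Let $E\subset\operatorname{Sym}^d(Y\times\mathbb A^1)$ be the open set of configurations whose $\mathbb A^1$-coordinates are distinct. An $A$-point of $E$ is a monic polynomial $f\in A[w]$ of degree $d$ with invertible discriminant, together with a morphism $\operatorname{Spec}A[w]/(f)\to Y$.

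The variety $E$ is smooth. Choose a smooth projective compactification $W$ to which the projection $E\to\Sigma$ extends. It is rationally connected, being dominated by $(Y\times\mathbb P^1)^d$.

By Theorem A and Lemma 5.2, the map
$$(S_E)_\bullet\to(S_\Sigma)_\bullet\tag{5.1}$$
factors through the contractible space $(S_W)_\bullet$. It therefore suffices to prove that (5.1) is a homology isomorphism.

Put $A_p=A[u_0,\dots,u_p]/(\sum u_i-1)$. Let $H_p(A)$ be the set of pairs consisting of a point $x\in S_\Sigma(A)$ and a point of $S_E(A_p)$ lying over it. This defines a simplicial functor augmented to $S_\Sigma$, with $H_0=S_E$.

Contracting the algebraic simplex linearly to a vertex shows that each degeneracy map $(H_0)_\bullet\to(H_p)_\bullet$ is a homotopy equivalence. Apply Lemma 5.1 to $\mathbb Z[H_*]\to\mathbb Z[S_\Sigma]$. We are reduced to proving the following.

> For every test ring $V$ and every $x\in\Sigma(V(z))$, the fibre of $H_*(V)$ over $x$ is contractible.

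*Description of the fibre.* The ring $O=V(z)$ is the Gauss valuation ring of $\Bbbk(z)$, where $\Bbbk=\operatorname{Frac}V$. Its value group is divisible and its residue field has characteristic zero.

Write $x=\sum m_i[y_i]$ as a zero-cycle over $\Bbbk(z)$. Let $O_i$ be the integral closure of $O$ in the residue field of $y_i$.

The ring $O_i$ is finite étale over $O$. Indeed, the extensions of the valuation are unramified and, by Ostrowski's theorem, have no defect. So their residue degrees add up to the degree of $y_i$. Lift a generator of the product of their residue fields to an element $b\in O_i$. Its minimal polynomial has full degree and separable reduction. Hence $O[b]$ is étale and normal, and it equals $O_i$.

By properness, $y_i$ extends to a morphism $\operatorname{Spec}O_i\to Y$.

Tuples of monic polynomials $f_i\in O_i[w]$ of degrees $m_i$ are the points of an affine space $\mathbb A^d_O$. Let $h$ be the polynomial function
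$$h=\operatorname{disc}\textstyle\prod_i\operatorname{Norm}_{O_i/O}f_i$$
on this space. Over the algebraic closure of the residue field, $h$ becomes the discriminant of a product of generic monic polynomials. So some coefficient of $h$ is a unit.

Put $O'=V_p(z)$, which is a normal domain. We claim that $O'$-points of $E$ over $x$ correspond naturally to $O'$-points of $\{h\ne0\}$.

In one direction, a tuple $(f_i)$ with $h$ invertible gives the finite étale scheme $\coprod_i\operatorname{Spec}(O_i\otimes_O O')[w]/(f_i)$, mapped to $Y$ by the $y_i$.

In the other direction, take a point of $E(O')$ over $x$, with polynomial $f$. The fraction field of $O'$ is purely transcendental over $\Bbbk(z)$. Over this field, the part of the configuration above $y_i$ is defined by a unique monic polynomial $f_i$ of degree $m_i$. Since $f_i$ divides $f$, its coefficients are integral over $O'$. They therefore lie in the normal ring $O_i\otimes_O O'$. Also $\prod\operatorname{Norm}f_i=f$, so $h$ is invertible.

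These constructions are mutually inverse over the fraction field, and hence over $O'$.

*Filling boundaries.* We now show that every map from $\partial\Delta^p$ to the fibre extends over $\Delta^p$, for all $p\ge0$.

The simplicial ring $p\mapsto V_p(z)$ is contractible, since $u_1$ joins $0$ to $1$. So the boundary data extend to a vector $a\in V_p(z)^d$. Put $\theta=u_0\cdots u_p$ and
$$\tilde a=a+\theta\cdot\big(z^{M},z^{M^2},\dots,z^{M^d}\big).$$
This vector has the same boundary. We claim that $h(\tilde a)$ is a unit for large $M$. It suffices to show that it is nonzero modulo each maximal ideal $\mathfrak m$ of $V_p$.

If $\theta\in\mathfrak m$, this follows from the boundary data. Otherwise $h(a+\theta X)$ is a nonzero polynomial in $X=(X_1,\dots,X_d)$ modulo $\mathfrak m$.

Clear its denominators by one primitive polynomial, independent of $\mathfrak m$. Choose $M$ larger than the resulting degree in each of $z,X_1,\dots,X_d$. The substitution $X_i=z^{M^i}$ sends distinct monomials to distinct powers of $z$, so the result is nonzero. ∎

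Consider the monoid-valued functor $\mathcal M=\coprod_{d\ge0}S_{\operatorname{Sym}^dY}$, and let $\mathcal Q$ be its group completion.

**Corollary 5.4.** *The degree map $\mathcal Q_\bullet\to\mathbb Z$ is a weak equivalence.*

*Proof.* By Proposition 5.3, $\mathcal M_\bullet\to\mathbb N$ is a homology isomorphism. By the Künneth formula, so is the map of bar constructions $B\mathcal M_\bullet\to B\mathbb N$.

A commutative monoid and its group completion have weakly equivalent bar constructions. Hence $B\mathcal Q_\bullet\to B\mathbb Z$ is a homology isomorphism of connected simplicial abelian groups. It is therefore a weak equivalence. ∎

### 5.3. Conclusion

For a projective variety $X$, consider the monoid of Chow varieties of effective one-cycles. We take these varieties seminormal, so that sums, flat pullbacks and proper pushforwards are morphisms. Let $\mathcal Z_X$ be the group completion of the functor represented by this monoid.

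We use three standard facts from [Fr] and [FG].

- The simplicial group $(\mathcal Z_X)_\bullet$ is a model for $Z_1(X)$.
- Localization, homotopy invariance and the Dold–Thom theorem give
$$\pi_k\big(Z_1(\mathbb P^1\times Y)/Z_1(\{\infty\}\times Y)\big)\cong\pi_kZ_1(\mathbb A^1\times Y)\cong\pi_kZ_0(Y)\cong H_k(Y,\mathbb Z).$$
- Under these identifications, the cycle map is induced by
$$Z_1(Y)\wedge\mathbb P^1\to Z_1(\mathbb A^1\times Y),\qquad(G,a)\mapsto\{a\}\times G.$$

Consider the complex of functors
$$0\to\mathcal Z_Y\otimes\mathbb Z[\mathbb P^1]\xrightarrow{\ \alpha\ }\mathcal Z_{\mathbb P^1\times Y}\xrightarrow{\ \beta\ }\mathcal Q\to0.\tag{5.2}$$
Here $\alpha(G\otimes a)=\{a\}\times G$, and $\beta$ takes the generic fibre over $\mathbb P^1$.

To define $\beta$ in families, associate to an effective cycle $G$ the incidence divisor of pairs $(z,H)$, with $H$ a hyperplane, such that $\{z\}\times H$ meets $G$. This divisor depends algebraically on $G$. Its equation is the Chow form of the generic fibre, multiplied by a nonzero polynomial in $z$. So an $A$-point of the Chow variety gives an $A(z)$-point of $\operatorname{Sym}^dY$, embedded by Chow forms. This construction is additive and kills vertical cycles.

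Let $V$ be a test ring with fraction field $\Bbbk$. Apply the valuative criterion to the Chow varieties over $V$, and to the symmetric powers over $V(z)$. The value of (5.2) on $V$ is then the following sequence of groups of cycles:
$$0\to\bigoplus_{a\in\mathbb P^1(\Bbbk)}Z_1(Y_\Bbbk)\to Z_1(\mathbb P^1\times Y_\Bbbk)\to Z_0(Y_{\Bbbk(z)})\to0.$$
It is exact, because an irreducible curve either lies in a fibre or is the closure of a closed point of the generic fibre. By Lemma 5.1, (5.2) yields a long exact sequence of homotopy groups.

Divide the first two terms of (5.2) by the direct summand $\mathcal Z_Y$ at $\infty$. By the Eilenberg–Zilber theorem, the first term then has $k$-th homotopy group
$$\pi_{k-2}Z_1(Y)\otimes H_2(\mathbb P^1,\mathbb Z)=L_1H_k(Y).$$
The long exact sequence becomes
$$\cdots\to\pi_{k+1}\mathcal Q_\bullet\to L_1H_k(Y)\to H_k(Y,\mathbb Z)\to\pi_k\mathcal Q_\bullet\to\cdots,$$
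and the middle arrow is the cycle map. By Corollary 5.4, both outer groups vanish for $k\ge2$. This proves Theorem B. ∎
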